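\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\one}{\mathbf{1}}

\title{The chromatic Erd\H{o}s--Gy\'arf\'as problem for graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edges of $K_N$ can be colored with $\lceil \log_2 N\rceil$ colors so that any $d$ color classes together have chromatic number at most $2^d$. How many colors are needed to replace $2^d$ by a smaller number? This is the chromatic version, introduced by Conlon, Fox, Lee and Sudakov, of the Erd\H{o}s--Gy\'arf\'as problem on generalized Ramsey numbers. For $d=2$ they showed that the answer lies between $(\log N)^{2-o(1)}$ and $2^{O(\sqrt{\log N})}$. We prove that for every fixed $d\ge 2$ the answer is $2^{(\log N)^{\Theta(1)}}$. This determines exactly when the chromatic Erd\H{o}s--Gy\'arf\'as function is logarithmic, and shows that in all other cases it exceeds every power of $\log N$. Our result holds for the fractional chromatic number and in every uniformity, and we give a construction showing that its quasipolynomial form is correct in every uniformity. The proof combines an entropy argument with boosting.
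\end{abstract}

\section{Introduction}

For a $k$-uniform hypergraph $H$, let $f(N,H,q)$ be the least number of colors in an edge-coloring of the complete $k$-uniform hypergraph $K_N^{(k)}$ in which every copy of $H$ receives at least $q$ colors. For $q=2$, estimating this function amounts to estimating the multicolor Ramsey numbers of $H$. For cliques it was studied systematically by Erd\H{o}s and Gy\'arf\'as \cite{EG}; see \cite{survey,JJ} for later developments. Brada\v{c}, Fox and Sudakov \cite{BFS} ended their paper on Ramsey numbers of hypergraphs with a given size by proposing to study it in general.

The least understood range is the one between logarithmic and polynomial growth. Mubayi \cite{Mubayi} showed that $f(N,K_4,3)\le 2^{O(\sqrt{\log N})}$, and Conlon, Fox, Lee and Sudakov \cite{CFLS-EG} proved that $f(N,K_p,p-1)=N^{o(1)}$ for every $p$. In the other direction, Fox and Sudakov \cite{FS} proved that $f(N,K_4,3)=\Omega(\log N)$. It is a basic question whether the intermediate growth of Mubayi's coloring is forced, or whether a polylogarithmic number of colors could do the same work.

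Mubayi's coloring does much more than avoid two-colored copies of $K_4$: in a suitable variant, any two color classes together are $3$-colorable. In their work on Shelah's cube lemma, Conlon, Fox, Lee and Sudakov \cite{CFLS-grid} therefore introduced the \emph{chromatic Erd\H{o}s--Gy\'arf\'as function} $f_\chi(N,p,q)$. It is the least number of colors in an edge-coloring of $K_N$ in which every subgraph of chromatic number $p$ receives at least $q$ colors. Equivalently, the union of any $q-1$ color classes has to be $(p-1)$-colorable.

The chromatic number of a union of graphs is at most the product of their chromatic numbers, so $f_\chi(N,p,q)=\Omega(\log N)$ for all fixed $p$ and $q$. Coloring a pair of binary strings by the first position in which they differ gives $f_\chi(N,2^d+1,d+1)\le\lceil\log N\rceil$. For the first case not covered by this binary coloring, it was proved in \cite{CFLS-grid} that
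\begin{equation}\label{eq:old}
\Omega\Big(\frac{\log^2N}{\log\log N}\Big)\le f_\chi(N,4,3)\le 2^{6\sqrt{\log N}}.
\end{equation}
In terms of the number $r$ of colors, the largest admissible $N$ lies between $2^{\Omega(\log^2 r)}$ and $2^{O(\sqrt{r\log r})}$. These bounds leave the following problem open.

\begin{problem}\label{prob}
Let $d\ge2$ be fixed. Can $K_N$ be edge-colored with $(\log N)^{O(1)}$ colors so that the union of any $d$ color classes has chromatic number less than $2^d$?
\end{problem}

We show that the answer is negative for every $d$, and that it is the upper bound in \eqref{eq:old} which has the correct form. The argument works in all uniformities and for the fractional chromatic number, so we state the result in this generality.

A set of vertices in a hypergraph is \emph{independent} if it contains no edge. We call a hypergraph \emph{$\rho$-covered} if it has a random independent set containing each vertex with probability at least $\rho$. Its \emph{fractional chromatic number} $\chi_f$ is the least value of $1/\rho$ for which this holds. Clearly $\chi_f\le\chi$. Given an edge-coloring of $K_N^{(k)}$ and a set $S$ of colors, we write $G_S$ for the spanning subhypergraph formed by the edges whose color lies in $S$. Throughout the paper,
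\[ \kappa=\frac{k}{k-1}. \]

The binary coloring has an analogue in every uniformity. By a random choice, there are $O_k(\log N)$ maps $[N]\to[k]$ such that every $k$-set is mapped bijectively by one of them. Color each edge by such a map. Every color class is $k$-partite, and deleting a random part for each color in $S$ shows that $\chi_f(G_S)\le\kappa^{|S|}$. Our main theorem says that this bound cannot be improved even with far more colors.

\begin{theorem}\label{thm:main}
For all $k\ge2$, $d\ge1$ and $\varepsilon>0$ there is a constant $C$ such that the following holds. If $r\ge 2$ and $N\ge2^{C\log^4r}$, then in every $r$-coloring of the edges of $K_N^{(k)}$ there is a set $S$ of at most $d$ colors with $\chi_f(G_S)\ge\kappa^d-\varepsilon$.
\end{theorem}

For graphs this gives the following dichotomy.

\begin{corollary}\label{cor}
Let $p\ge3$ and $2\le q\le\binom p2$ be fixed. If $p>2^{q-1}$, then $f_\chi(N,p,q)=\Theta(\log N)$. If $p\le2^{q-1}$, then
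\[ f_\chi(N,p,q)\ge 2^{\Omega((\log N)^{1/4})}. \]
At the threshold $p=2^{q-1}$ we have $f_\chi(N,p,q)=2^{(\log N)^{\Theta(1)}}$.
\end{corollary}

\begin{proof}
The first statement was explained above. The second follows from Theorem~\ref{thm:main} with $k=2$, $d=q-1$ and $\varepsilon=1/2$, since the chromatic number is an integer. For the last one, we use the coloring from \cite{CFLS-grid} which gives the upper bound in \eqref{eq:old}. Its color classes are bipartite, and any two of them together are $3$-colorable. So any $d\ge2$ of them together have chromatic number at most $3\cdot2^{d-2}<2^d$.
\end{proof}

We also extend Mubayi's construction to hypergraphs. This shows that, for all $k,d\ge2$ and small $\varepsilon$, the exponent $4$ in Theorem~\ref{thm:main} cannot be replaced by a number smaller than $2$.

\begin{theorem}\label{thm:construction}
For every $k\ge2$ there is $c_k>0$ such that for every $N\ge k$, the edges of $K_N^{(k)}$ can be colored with $2^{O_k(\sqrt{\log N})}$ colors so that $\chi_f(G_S)\le(1-c_k)\kappa^{|S|}$ for every set $S$ of at least two colors.
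\end{theorem}

We stress that these results concern the chromatic problem. They do not decide whether $f(N,K_4,3)$ is polylogarithmic.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:construction} in Section~\ref{sec:construction}, and we discuss what remains open in Section~\ref{sec:remarks}. Logarithms and entropies are in base $2$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We begin with an outline. Suppose that $G_S$ is $\rho$-covered whenever $|S|\le d$. We will find a large set of vertices on which any $d-1$ colors form a hypergraph that is nearly $\kappa\rho$-covered. If $\rho>\kappa^{-d}$, then after $d-1$ such steps no color can appear at all.

The factor $\kappa$ has a simple source. Consider a $k$-partite piece in which a color $\gamma$ is dense and well distributed. A set with no edge of color $\gamma$ must almost avoid one of the $k$ parts, so it is denser than average on the others. The difficulty is that this gain holds only for most vertices. The exceptional vertices depend on the other $d-1$ colors, and every vertex may be exceptional for some choice of them.

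We therefore let each vertex $x$ choose its own distribution $\mu_x$ on tuples of $d-1$ colors. The main step, Lemma~\ref{lem:predict}, shows that whatever these distributions are, the factor $\kappa$ can be gained on average after revealing only $O(\log^3r)$ bits of information about each vertex. We then apply this lemma $O(\log r)$ times, each vertex moving its weight to the tuples for which it has been served badly so far. This last step is the boosting method of Freund and Schapire \cite{FreundSchapire}, used much as in the work of Moran and Yehudayoff \cite{MY} on sample compression. The two claims in the proof of Lemma~\ref{lem:predict} are in the spirit of correlation rounding \cite{BRS} and of information-theoretic generalization bounds \cite{XR}, respectively.

We use standard facts about the entropy $H$, the mutual information $I$ and the Kullback--Leibler divergence, all of which can be found in \cite{CT}. Pinsker's inequality implies that the total variation distance between two distributions is at most the square root of their divergence. The \emph{total correlation} of $X_1,\dots,X_k$ given $Y$ is
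\[ \TC(X_1,\dots,X_k\mid Y)=\sum_{i=1}^kH(X_i\mid Y)-H(X_1,\dots,X_k\mid Y). \]
It is the expected divergence of the conditional joint distribution from the product of its marginals. In particular, it does not increase if each $X_i$ is replaced by a function of $(X_i,Y)$.

\begin{lemma}\label{lem:predict}
For all $k\ge2$ and $\rho,\varepsilon>0$ there is $C$ such that the following holds. Let $R\ge r\ge2$, let $\cT$ be a set of size $R$, and let $V$ be a set of size at least $2^{C\log^3R}$ whose $k$-subsets are colored with $r$ colors. Let $\omega$ be a random element of a finite set $\Omega$. Suppose that for each color $\gamma$ and each $\tau\in\cT$, we are given a random set $A_{\gamma,\tau}(\omega)\subseteq V$ which never contains an edge of color $\gamma$ and which contains each vertex with probability exactly $\rho$. Finally, for each $x\in V$ let $\mu_x$ be a probability distribution on $\cT$.

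Then there are a set $\cW$ of size at most $2^{C\log^3R}$, a map $\psi\colon V\to\cW$, and sets $B(w,\tau)$ for $w\in\cW$ and $\tau\in\cT$, each equal to $A_{\gamma,\tau}(\omega)$ for some color $\gamma$ and some $\omega\in\Omega$, such that
\[ \frac1{|V|}\sum_{x\in V}\mu_x\big(\{\tau: x\in B(\psi(x),\tau)\}\big)\ge\kappa\rho-\varepsilon. \]
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1)$ so small that $\eta=(2\sqrt\delta)^{1/k}$ satisfies $\eta\le\rho$ and $2\eta+\sqrt\delta\le\varepsilon$. Set
\[ m=\lceil\delta^{-1}\log R\rceil\qquad\text{and}\qquad L=\lceil\delta^{-1}(km+1)\log R\rceil=O(\log^2R). \]

Choose $x_1\in V$ uniformly at random, and then a list $\Lambda=(\tau_1,\dots,\tau_{L+m})$ of independent samples from $\mu_{x_1}$. Next, choose $x_2,\dots,x_k$ independently from the conditional distribution of $x_1$ given $\Lambda$. Given $\Lambda$, the vertices $x_1,\dots,x_k$ are thus independent and identically distributed. Moreover, the joint distribution of $(x_1,\dots,x_k,\Lambda)$ is invariant under permuting the vertices, and also under permuting the entries of the list.

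Summing over all possible lists $\lambda$, we have
\[ \Pr[x_1=x_2]=\sum_\lambda\sum_{x\in V}\Pr[x_1=x,\Lambda=\lambda]\,\Pr[x_2=x\mid\Lambda=\lambda]\le\frac{R^{L+m}}{|V|}. \]
Hence, for large $C$, the vertices $x_1,\dots,x_k$ are distinct with probability at least $1-\delta$. If they are distinct, let $\gamma$ be the color of $\{x_1,\dots,x_k\}$. Otherwise let $\gamma$ be some fixed color.

Let $\omega_1,\dots,\omega_L$ be copies of $\omega$, independent of each other and of everything above. Put $Z=(\tau_1,\dots,\tau_L,\omega_1,\dots,\omega_L)$, and note that $Z$ omits the last $m$ entries of the list. For $i\in[k]$ and $j\in[L]$, define
\[ b_{i,j}=\one\big[x_i\in A_{\gamma,\tau_j}(\omega_j)\big]\qquad\text{and}\qquad u_{i,j}=\Pr[b_{i,j}=1\mid Z,\gamma,b_{i,1},\dots,b_{i,j-1}]. \]

\begin{claim}\label{cl:min}
There is $j\in[L]$ such that $\E\min_{i\in[k]}u_{i,j}\le\eta$.
\end{claim}

\begin{proof}
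Let $Z'=(\tau_{L+1},\dots,\tau_{L+m})$. For each $i$ we have
\[ H(x_i\mid Z,\gamma)\le H(x_i\mid Z)\le H(x_i\mid Z,Z')+m\log R. \]
Since the vertices are independent given $(Z,Z')$, we also have
\[ H(x_1,\dots,x_k\mid Z,\gamma)\ge H(x_1,\dots,x_k\mid Z,Z')-\log r=\sum_{i=1}^kH(x_i\mid Z,Z')-\log r. \]
Therefore $\TC(x_1,\dots,x_k\mid Z,\gamma)\le(km+1)\log R\le\delta L$. The row $b_i=(b_{i,1},\dots,b_{i,L})$ is a function of $(x_i,Z,\gamma)$, so $\TC(b_1,\dots,b_k\mid Z,\gamma)\le\delta L$ as well.

Let $P_j$ be the conditional distribution of the column $(b_{1,j},\dots,b_{k,j})$ given $Z$, $\gamma$ and all earlier columns. Let $Q_j$ be the product of the Bernoulli distributions with means $u_{1,j},\dots,u_{k,j}$. Expanding every entropy by the chain rule gives
\[ \TC(b_1,\dots,b_k\mid Z,\gamma)=\sum_{j=1}^L\E\, D_{\mathrm{KL}}(P_j\,\|\,Q_j). \]
Choose $j$ whose summand is at most $\delta$. By the inequalities of Pinsker and Jensen, the expected total variation distance between $P_j$ and $Q_j$ is at most $\sqrt\delta$.

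If $x_1,\dots,x_k$ are distinct, then they form an edge of color $\gamma$, so they do not all lie in $A_{\gamma,\tau_j}(\omega_j)$. Thus the $j$-th column consists of ones with probability at most $\delta$. It follows that $\E\prod_iu_{i,j}\le\delta+\sqrt\delta\le2\sqrt\delta$. As $(\min_iu_{i,j})^k\le\prod_iu_{i,j}$, Jensen's inequality completes the proof.
\end{proof}

Fix this $j$, write $u_i=u_{i,j}$, and let
\[ W=\big(\gamma,\ (\tau_\ell)_{\ell\in[L]\setminus\{j\}},\ (\omega_\ell)_{\ell\in[L]\setminus\{j\}},\ b_{1,1},\dots,b_{1,j-1}\big). \]
Then $\omega_j$ is independent of $(x_1,W,\tau_j)$. Consequently $u_1=u(W,\tau_j,\omega_j)$, where
\[ u(w,\tau,\omega)=\Pr\big[x_1\in A_{\gamma,\tau}(\omega)\mid W=w,\ \tau_j=\tau\big] \]
and $\gamma$ is the color recorded in $w$. For fixed $w$ and $\tau$ we have $\E_\omega u(w,\tau,\omega)=\rho$, and so $\E u_1=\rho$. By symmetry, $u_1,\dots,u_k$ all have the same distribution.

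The Cauchy--Schwarz inequality, applied to the $k-1$ largest of these numbers, gives
\[ \sum_{i=1}^ku_i^2\ge\frac1{k-1}\Big(\sum_{i=1}^ku_i-\min_iu_i\Big)^2. \]
Taking expectations and using Jensen's inequality and Claim~\ref{cl:min}, we obtain
\[ \E u_1^2\ge\frac{(k\rho-\eta)^2}{k(k-1)}\ge\kappa\rho^2-2\rho\eta. \]

Define $B(w,\tau)=A_{\gamma,\tau}(\omega^*)$, where $\omega^*$ maximizes $u(w,\tau,\cdot)$. If the event $\{W=w,\tau_j=\tau\}$ has probability zero, choose $\omega^*$ arbitrarily. Since $\E_\omega u(w,\tau,\omega)^2\le\rho\max_\omega u(w,\tau,\omega)$, we get
\begin{equation}\label{eq:train}
\Pr[x_1\in B(W,\tau_j)]\ge\frac{\E u_1^2}{\rho}\ge\kappa\rho-2\eta.
\end{equation}

This is not yet what we need, because $W$ contains the color $\gamma$, which may depend on $\tau_j$ even when $x_1$ is given. The last $m$ entries of the list were included to make this dependence negligible.

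\begin{claim}\label{cl:fresh}
$I(\tau_j;W\mid x_1)\le\delta$.
\end{claim}

\begin{proof}
Let $Y=(x_1,(\tau_\ell)_{\ell\in[L]\setminus\{j\}})$. The variable $W$ is a function of $Y$, $\gamma$ and $(\omega_\ell)_{\ell\ne j}$. The $\omega_\ell$ are independent of $(x_1,\Lambda,\gamma)$, and the entries of $\Lambda$ are independent given $x_1$. Hence $I(\tau_j;W\mid x_1)\le I(\tau_j;\gamma\mid Y)$.

Let $M=\{j,L+1,\dots,L+m\}$. Given $Y$, the variables $\tau_\ell$ with $\ell\in M$ are independent, so
\[ \sum_{\ell\in M}I(\tau_\ell;\gamma\mid Y)\le I\big((\tau_\ell)_{\ell\in M};\gamma\mid Y\big)\le\log r. \]
By the invariance under permuting the list, the $m+1$ terms on the left are equal. Each is therefore at most $(\log r)/(m+1)\le\delta$.
\end{proof}

Let $\tau'$ be a new sample from $\mu_{x_1}$, independent of $W$ given $x_1$. The quantity in Claim~\ref{cl:fresh} is exactly the divergence of the distribution of $(x_1,W,\tau_j)$ from that of $(x_1,W,\tau')$. So \eqref{eq:train} and Pinsker's inequality give
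\[ \Pr[x_1\in B(W,\tau')]\ge\kappa\rho-2\eta-\sqrt\delta\ge\kappa\rho-\varepsilon. \]

Condition on values of $(\omega_\ell)_{\ell\ne j}$ for which this inequality still holds. The vertex $x_1$ remains uniform, and $\tau'$ remains a sample from $\mu_{x_1}$ which is independent of $W$ given $x_1$. Let $\cW$ be the set of values that $W$ can now take. Then $|\cW|\le rR^{L-1}2^{L-1}\le R^{2L}\le2^{C\log^3R}$ for large $C$. For each $x$, let $\psi(x)$ be an element $w\in\cW$ maximizing $\mu_x(\{\tau:x\in B(w,\tau)\})$. This choice does at least as well as the random choice $W$, which proves the lemma.
\end{proof}

Next we turn this statement about averages into one about all tuples of colors at once.

\begin{lemma}\label{lem:boost}
For all $k,d\ge2$ and $0<\rho'<\kappa\rho$ there is $C$ such that the following holds. Let $r\ge 2$ and let $V$ be a set of size at least $2^{C\log^4r}$ whose $k$-subsets are colored with $r$ colors. Suppose that $G_S$ is $\rho$-covered whenever $|S|\le d$. Then there is $U\subseteq V$ with $|U|\ge2^{-C\log^4r}|V|$ such that $G_S[U]$ is $\rho'$-covered whenever $|S|\le d-1$.
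\end{lemma}

\begin{proof}
Let $\varepsilon=(\kappa\rho-\rho')/3$. Let $\cT$ be the set of all $(d-1)$-tuples of colors, so that $R=|\cT|=r^{d-1}$, and write $S(\tau)$ for the set of colors appearing in $\tau$. For each color $\gamma$ and each $\tau\in\cT$, take a random independent set $A_{\gamma,\tau}$ of $G_{S(\tau)\cup\{\gamma\}}$ containing each vertex with probability at least $\rho$. By deleting vertices at random, we may make each of these probabilities exactly $\rho$. We may also assume that all these sets are defined on one finite probability space.

We apply Lemma~\ref{lem:predict} in $T=\lceil2\varepsilon^{-2}\ln R\rceil$ rounds. Round $t$ produces a map $\psi_t$ and sets $B_t(w,\tau)$, and we put
\[ g_t(x,\tau)=\one\big[x\in B_t(\psi_t(x),\tau)\big]. \]
The distribution $\mu_x^t$ used in round $t$ gives $\tau$ a probability proportional to $\exp(-\varepsilon\sum_{s<t}g_s(x,\tau))$. Write
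\[ g_t(x)=\sum_{\tau\in\cT}\mu_x^t(\tau)g_t(x,\tau)\qquad\text{and}\qquad g(x)=\frac1T\sum_{t=1}^Tg_t(x). \]
By Lemma~\ref{lem:predict}, the average of $g$ over $V$ is at least $\kappa\rho-\varepsilon$. Since $g\le1$, the set $V'=\{x:g(x)\ge\kappa\rho-2\varepsilon\}$ has size at least $\varepsilon|V|$.

Fix $x\in V'$ and let $\Phi_t=\sum_\tau\exp(-\varepsilon\sum_{s\le t}g_s(x,\tau))$. Then $\Phi_0=R$ and, as $1-e^{-\varepsilon}\ge\varepsilon-\varepsilon^2/2$,
\[ \Phi_t=\Phi_{t-1}\big(1-(1-e^{-\varepsilon})g_t(x)\big)\le\Phi_{t-1}\exp\big(-\varepsilon g_t(x)+\varepsilon^2/2\big). \]
Each summand of $\Phi_T$ is therefore at most $R\exp(-\varepsilon Tg(x)+\varepsilon^2T/2)$. Taking logarithms, we find that for every $\tau\in\cT$,
\begin{equation}\label{eq:regret}
\frac1T\sum_{t=1}^Tg_t(x,\tau)\ge g(x)-\frac\varepsilon2-\frac{\ln R}{\varepsilon T}\ge\kappa\rho-3\varepsilon=\rho'.
\end{equation}

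The sequence $(\psi_1(x),\dots,\psi_T(x))$ takes at most $2^{O(T\log^3R)}=2^{O(\log^4r)}$ values. So it is equal to a fixed sequence $(w_1,\dots,w_T)$ on some set $U\subseteq V'$ of size at least $2^{-O(\log^4r)}|V|$. Given $\tau$, choose $t\in[T]$ uniformly at random. The set $B_t(w_t,\tau)\cap U$ is independent in $G_{S(\tau)}[U]$, and by \eqref{eq:regret} it contains each vertex of $U$ with probability at least $\rho'$. Every nonempty set of at most $d-1$ colors is of the form $S(\tau)$, so we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon<\kappa^d-1$. Let $\rho_0=1/(\kappa^d-\varepsilon)$, and suppose for a contradiction that $G_S$ is $\rho_0$-covered whenever $|S|\le d$. Since $\kappa^{d-1}\rho_0>1/\kappa$, we can choose $\theta\in(0,1)$ such that the numbers $\rho_i=(\theta\kappa)^i\rho_0$ satisfy $\rho_{d-1}>1/\kappa$.

If $C$ is large enough, we may apply Lemma~\ref{lem:boost} $d-1$ times. This gives sets $[N]=U_0\supseteq U_1\supseteq\dots\supseteq U_{d-1}$ with $|U_{d-1}|\ge k$ such that $G_S[U_i]$ is $\rho_i$-covered whenever $|S|\le d-i$. Take any edge $e\subseteq U_{d-1}$ and let $\gamma$ be its color. Some random independent set of $G_{\{\gamma\}}[U_{d-1}]$ contains, in expectation, at least $k\rho_{d-1}>k-1$ vertices of $e$. But an independent set contains at most $k-1$ of them, a contradiction.
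\end{proof}

\section{Proof of Theorem~\ref{thm:construction}}\label{sec:construction}

The coloring below is a hypergraph version of Mubayi's coloring \cite{Mubayi}, in the form used in \cite{CFLS-grid}. We first define it, then explain where the saving comes from, and finally give the details.

\subsection{Setup}

Let $t=\lceil\sqrt{\log N}\rceil$ and $K=2^{3kt}$, and note that $K\ge k^4$. Assign to each vertex $x$ an independent uniformly random word $(x(1),\dots,x(t))\in[K]^t$. In a given coordinate, $k$ given vertices fail to have distinct entries with probability at most $k^2/K\le K^{-1/2}$. So they fail in all coordinates with probability at most $K^{-t/2}<N^{-k}$. We may therefore fix the words so that any $k$ vertices have distinct entries in some coordinate.

Given an edge, let $i$ be the first such coordinate, and label the vertices of the edge $x_1,\dots,x_k$ so that $x_1(i)<\dots<x_k(i)$. The color of the edge records the following data:
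\begin{itemize}
\item the coordinate $i$, which we call the \emph{pivot} of the color;
\item the entries $x_1(i),\dots,x_k(i)$, which we call its \emph{values};
\item for all $j\in[t]$ and $1\le a<a'\le k$, whether or not $x_a(j)=x_{a'}(j)$.
\end{itemize}
The number of colors is at most $tK^k2^{k^2t}=2^{O_k(\sqrt{\log N})}$.

\subsection{Proof outline}

A single color class is $\kappa^{-1}$-covered: choose one of its $k$ values at random and delete all vertices having this entry at the pivot. Doing this independently for two colors keeps each vertex with probability at least $\kappa^{-2}$. To do better, we use what each color records about the pivot of the other. If one of them has $k$ distinct entries there, we can destroy both colors by allowing only $k-1$ entries in that coordinate. Otherwise, each color forces two of its vertices to agree at the other pivot, and this lets the two deleted sets overlap more than they would by chance.

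\subsection{Formal proof}

\begin{lemma}\label{lem:two}
There is $\rho_k>\kappa^{-2}$, depending only on $k$, such that $G_{\{\gamma,\gamma'\}}$ is $\rho_k$-covered for any two colors $\gamma$ and $\gamma'$.
\end{lemma}

\begin{proof}
Let $\gamma$ have pivot $i$ and values $\alpha_1,\dots,\alpha_k$, and let $\gamma'$ have pivot $j$ and values $\beta_1,\dots,\beta_k$. For a vertex $x$, put $u(x)=a$ if $x(i)=\alpha_a$, and $u(x)=*$ if there is no such $a$. Define $v(x)$ in the same way from $x(j)$ and $\beta_1,\dots,\beta_k$. Then $u$ takes every value in $[k]$ on each edge of color $\gamma$, and $v$ does so on each edge of color $\gamma'$.

\medskip
\noindent\emph{Case 1: the edges of one color have $k$ distinct entries at the pivot of the other.}
By symmetry, assume that the edges of color $\gamma$ have $k$ distinct entries in coordinate $j$. Choose $a,b\in[k]$ independently and uniformly, and let
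\[ A=\{x:u(x)\ne a,\ v(x)\ne b\},\qquad A'=\{x:v(x)\in[k]\setminus\{b\}\}. \]
Clearly $A$ is independent in $G_{\{\gamma,\gamma'\}}$. So is $A'$, because its vertices have at most $k-1$ different entries in coordinate $j$. Take $A'$ with probability $\lambda=1/(2k)$ and $A$ otherwise. A vertex with $v(x)\ne*$ lies in the chosen set with probability at least $(1-\lambda)\kappa^{-2}+\lambda\kappa^{-1}$. A vertex with $v(x)=*$ lies in it with probability at least $(1-\lambda)\kappa^{-1}$. Both numbers exceed $\kappa^{-2}$.

\medskip
\noindent\emph{Case 2: each color has a repeated entry at the pivot of the other.}
Replace the symbol $*$ by $1$, and call $(u(x),v(x))\in[k]^2$ the \emph{type} of $x$. Since colors record which entries are equal, there are $a_1\ne a_2$ such that every edge of color $\gamma$ contains vertices of types $(a_1,b)$ and $(a_2,b)$ for some $b$. Similarly, there are $b_1\ne b_2$ such that every edge of color $\gamma'$ contains vertices of types $(a,b_1)$ and $(a,b_2)$ for some $a$. After permuting the rows and columns of $[k]^2$, we may assume that $\{a_1,a_2\}=\{b_1,b_2\}=\{1,2\}$.

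Call a set of types independent if the vertices of these types form an independent set in $G_{\{\gamma,\gamma'\}}$. Every edge of either color has a vertex whose type lies in
\[ D=\{(1,1),(2,2)\}\cup\{(1,b):b\ge3\}\cup\{(a,1):a\ge3\}. \]
Thus $J=[k]^2\setminus D$ is independent, and $|J|=(k-1)^2+1$. The sets $Q_{a,b}=([k]\setminus\{a\})\times([k]\setminus\{b\})$ are also independent. Their indicator vectors form a basis of $\mathbb{R}^{[k]^2}$, since they are the rows of the tensor square of the invertible $k\times k$ matrix with zeros on the diagonal and ones elsewhere. So we can write $\one_J=\sum_{a,b}z_{a,b}\one_{Q_{a,b}}$ with coefficients depending only on $k$. Summing over all types gives $\sum_{a,b}z_{a,b}=1+(k-1)^{-2}$.

Choose $\lambda>0$, depending only on $k$, such that $\lambda z_{a,b}\le k^{-2}$ for all $a$ and $b$. Then
\[ \lambda\one_J+\sum_{a,b}(k^{-2}-\lambda z_{a,b})\one_{Q_{a,b}}=k^{-2}\sum_{a,b}\one_{Q_{a,b}}=\kappa^{-2}\one_{[k]^2}. \]
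The coefficients on the left are nonnegative and sum to $1-\lambda(k-1)^{-2}<1$. Normalizing them gives a random independent set which contains each vertex with probability $\kappa^{-2}/(1-\lambda(k-1)^{-2})>\kappa^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Let $|S|=d\ge2$. For two of the colors in $S$, take the random independent set from Lemma~\ref{lem:two}. For each remaining color, independently take a random independent set of its class containing each vertex with probability at least $\kappa^{-1}$. The intersection of these sets shows that $G_S$ is $\rho_k\kappa^{-(d-2)}$-covered. The theorem follows with $c_k=1-1/(\rho_k\kappa^2)>0$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

For fixed $k,d\ge2$ and small $\varepsilon$, the least $N$ for which the conclusion of Theorem~\ref{thm:main} holds lies between $2^{\Omega(\log^2r)}$ and $2^{O(\log^4r)}$. It would be interesting to find the correct exponent, and in particular to decide whether $f_\chi(N,4,3)=2^{\Theta(\sqrt{\log N})}$. In our proof there are $O(\log r)$ rounds, each uses a list of length $O(\log^2r)$, and each entry of the list costs $O(\log r)$ bits.

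We have also kept $d$ fixed. The constant in Lemma~\ref{lem:predict} grows like a power of $1/\rho$, and hence exponentially in $d$. We do not know whether a version of Theorem~\ref{thm:main} holds when $\log N$ is only polynomial in $d$ and $\log r$.

The main question left open is whether the same quasipolynomial bound holds for cliques, that is, whether $f(N,K_4,3)\ge2^{(\log N)^c}$ for some $c>0$. Our argument needs the union of two color classes to have independent sets covering each vertex with constant probability. A $K_4$-free graph need not have such sets, so a further idea is required.

\end{document}
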